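\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newenvironment{para}{\par\smallskip\refstepcounter{equation}\noindent\textbf{\theequation.}}{\par\smallskip}

\newcommand{\ot}{\otimes}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Asf}{(A,\sigma,f)}
\newcommand{\Bt}{(B,\tau)}
\newcommand{\Fs}{F_{\mathrm{sep}}}
\newcommand{\ks}{k_{\mathrm{sep}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\binv}{{\bar{\ }}}
\newcommand{\qform}[1]{\langle #1\rangle}
\newcommand{\pform}[1]{\langle\!\langle #1\rangle\!\rangle}
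\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Degree 12 and Clifford invariant of index 2]{Pfister's theorem in degree 12\\ for Clifford invariants of index 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using pencils of half-spinors, we describe the orthogonal involutions and quadratic pairs of degree 12 with trivial discriminant and Clifford invariant of index at most 2, over any field. The bound on the index is sharp. We also show that the Kneser--Tits problem has a negative answer for groups of type $E_7$ with anisotropic kernel of type $D_6$.
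\end{abstract}

\maketitle

Pfister \cite{Pf} showed that a 12-dimensional quadratic form with trivial discriminant and Clifford invariant is divisible by a binary form, and is a sum of three forms similar to norms of quaternion algebras. Garibaldi and Qu\'eguiner-Mathieu \cite{GQ} carried his theorem over to central simple algebras with orthogonal involution. Our aim is to weaken their hypotheses: we allow the Clifford invariant to have index 2, and the base field to have any characteristic.

Here is the state of the question in characteristic $\ne 2$. Let $(A,\s)$ have degree 12, trivial discriminant and trivial Clifford invariant. By \cite[Th.~3.1]{GQ}, the algebra $A$ contains a quadratic \'etale algebra on whose centralizer $\s$ induces a unitary involution, with discriminant algebra Brauer-equivalent to $A$. Qu\'eguiner-Mathieu and Tignol refined this twice. They proved that $(A,\s)$ is an orthogonal sum of three algebras of degree 4 with trivial discriminant \cite[Th.~3.2]{QT1}, and that it is a tensor product of algebras with involution of degrees 6 and 2 \cite[Th.~1.3]{QT3}. These results rest on an open orbit in a projective half-spin representation, and they need that representation to be defined over the base field. When the Clifford invariant has index 2 it is not, and the conclusions are false, see \cite[Rem.~1.2]{QT3} and Example \ref{nonsplit.eg}. Yet this is the case that governs type $E_7$: up to extensions of odd degree, every Lie algebra of that type is built from an involution of degree 12 with trivial discriminant and Clifford invariant of index $\le 2$ \cite{Pe}.

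We prove in Theorem \ref{main} that the decomposition into three summands survives in index 2, provided the Galois group is allowed to permute the summands. That is, $A$ contains a cubic \'etale algebra of symmetric elements whose centralizer is a product of two quaternion algebras with canonical involution. In index 1, the theorem gives back the three decompositions above and extends them to characteristic 2. For quadratic forms, it says that a 12-dimensional form with trivial discriminant and Clifford invariant of index $\le 2$ is the transfer of a scaled quaternion norm from a cubic \'etale algebra (Corollary \ref{forms}). This is an analogue of a theorem of Izhboldin and Karpenko on 8-dimensional forms and quadratic \'etale algebras \cite[Th.~16.10]{IK}. The statement fails in index 4 (Example \ref{index4.eg}).

\smallskip
There are four sections. The first introduces cubic extensions and computes their invariants. The second shows that a general pencil of half-spinors determines a splitting of the 12-dimensional space into three 4-dimensional ones. The third deduces the main theorem and shows that it is sharp. The fourth concerns groups of type $E_7$ and can be read independently.

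In terms of algebraic groups, Theorem \ref{main} implies that a group of type $^1\!D_6$ with a half-spin Tits algebra of index $\le 2$ has a subgroup isogenous to $R_{E/F}(\SL_1(Q_+)\times\SL_1(Q_-))$, where $E$ is cubic \'etale and $Q_\pm$ are quaternion $E$-algebras. The anisotropic groups for which that Tits algebra is split are the kernels of the groups of Tits index $E_{7,1}^{66}$, and \cite{GQ} ends by pointing to the Kneser--Tits problem for these. \v{C}esnavi\v{c}ius \cite{Ce} recently gave a positive answer over fields of cohomological dimension $\le 2$. For the index $E_{8,2}^{66}$, whose kernel also has type $D_6$, the answer is positive over all fields \cite{PTW}. In contrast, we show in Theorem \ref{KT} and Corollary \ref{KT.cor} that for $E_{7,1}^{66}$ it is negative in general. We know of no earlier counterexample of exceptional type.

\subsection*{Global conventions}
The base field $F$ is arbitrary, and $\Gamma$ is the Galois group of a separable closure $\Fs$. Our reference for involutions and quadratic pairs is \cite{KMRT}. In characteristic $\ne2$, a quadratic pair $(\s,f)$ is just an orthogonal involution $\s$, and $f=\frac12\Trd$ may be ignored. Quadratic forms have nondegenerate polar form, and $\Ad_q$ is the split algebra with the quadratic pair adjoint to $q$. A \emph{Lagrangian} is a subspace of half the dimension on which $q$ vanishes.

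An algebra with quadratic pair $\Asf$ of degree 12 has \emph{trivial discriminant} if its Clifford algebra is a product $C_+\times C_-$ of central simple $F$-algebras. These have degree 32, and $[C_+]+[C_-]=[A]$ in the Brauer group \cite[9.12]{KMRT}. The \emph{index of the Clifford invariant} is the smaller of their indices.

For a quaternion algebra $Q$ over an \'etale $F$-algebra $E$, we write $n_Q$ for the norm form and $N_{E/F}(Q)$ for the corestriction. The latter is the algebra of $\Gamma$-invariants in the tensor product of the simple factors of $Q\ot_F\Fs$.

\section{Cubic extensions and their invariants}

\begin{para}\label{def}
Let $Q_+$ and $Q_-$ be quaternion algebras over a cubic \'etale $F$-algebra $E$. The algebra $Q_+\ot_EQ_-$ has a canonical quadratic pair $(\binv\ot\binv,f_\ot)$, with Clifford algebra $Q_+\times Q_-$. Conversely, every algebra of degree 4 with quadratic pair over $E$ that has this Clifford algebra is isomorphic to it \cite[5.20, 15.7, 15.12]{KMRT}.

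We call an $F$-algebra with quadratic pair $\Asf$ of degree 12 a \emph{cubic extension} of $(Q_+,Q_-)$ if $Q_+\ot_EQ_-$ embeds in $A$ as a unital $F$-subalgebra, in such a way that $\s$ restricts to $\binv\ot\binv$ and $f$ restricts to $\Tr_{E/F}\circ f_\ot$. For $E=F\times F\times F$, this means that $\Asf$ is an orthogonal sum of three algebras of degree 4 with trivial discriminant.
\end{para}

\begin{para}\label{frames}
Let $(V,q)$ be a 12-dimensional quadratic space over a separably closed field. The Clifford algebra $C(V)$ has a unique simple module $S$. It is the sum of two halves $S_+$ and $S_-$ of dimension 32, and $C_0(V)=\End(S_+)\times\End(S_-)$.

A \emph{frame} of $V$ is an unordered triple $\Phi=\{(V_i,e_i)\mid i=1,2,3\}$, where $V=V_1\perp V_2\perp V_3$, each $V_i$ has dimension 4, and $e_i$ is one of the two primitive central idempotents of $C_0(V_i)$. The algebras $C_0(V_i)$ commute with each other in $C_0(V)$, and we put
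\[
e_\Phi=e_1e_2e_3\quad\text{and}\quad S_\Phi=e_\Phi S.
\]

We will use the following coordinates. Write $V_i=X_i\ot Y_i$, where $X_i$ and $Y_i$ are symplectic planes, $q$ vanishes on decomposable tensors, and its polar form is the product of the symplectic forms. The simple $C(V_i)$-module is $X_i\oplus Y_i$, on which $x\ot y$ acts by
\[
x'\mapsto\qform{x,x'}\,y,\qquad y'\mapsto\qform{y',y}\,x\qquad(x'\in X_i,\ y'\in Y_i).
\]
Thus $C_0(V_i)=\End(X_i)\times\End(Y_i)$, and we choose the notation so that $e_i$ is the identity of $\End(X_i)$. The Lagrangians of $V_i$ form two rulings, the planes $x\ot Y_i$ and the planes $X_i\ot y$. If $u,u'$ is a basis of one of them, the nonzero product $uu'$ lies in $\End(X_i)$ for the first ruling and in $\End(Y_i)$ for the second. So \emph{the choice of $e_i$ amounts to the choice of a ruling of $V_i$}.

The module $S$ is the graded tensor product of the three modules $X_i\oplus Y_i$, and its halves are distinguished by the parity of the number of factors $Y_i$. In particular,
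\begin{equation}\label{corners}
S_\Phi=X_1\ot X_2\ot X_3\quad\text{and}\quad(1-e_1)(1-e_2)(1-e_3)S=Y_1\ot Y_2\ot Y_3
\end{equation}
lie in opposite halves of $S$. Note also that $x_1\ot x_2\ot x_3$ is killed by the Lagrangian $\bigoplus_i x_i\ot Y_i$.
\end{para}

\begin{para}\label{galois}
Given $\Asf$ of degree 12 over $F$, fix an identification of $\Asf\ot\Fs$ with $\Ad_q$ for a quadratic space $(V,q)$ over $\Fs$. An element $\gamma\in\Gamma$ acts on $\End(V)$ as conjugation by a $\gamma$-semilinear similitude of $V$, which is unique up to a scalar. The same similitude induces the action of $\gamma$ on $C\Asf\ot\Fs=C_0(V)$. In this way $\Gamma$ acts on the subspaces and on the frames of $V$.
\end{para}

\begin{prop}\label{descent}
Suppose that a frame $\Phi$ is stable under $\Gamma$, and let $E$ be the cubic \'etale algebra corresponding to the $\Gamma$-set $\Phi$. Then $\Asf$ has trivial discriminant and is a cubic extension of a pair $(Q_+,Q_-)$ of quaternion $E$-algebras such that
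\[
[N_{E/F}(Q_+)]=[C_+]\quad\text{and}\quad[N_{E/F}(Q_-)]=[C_-],
\]
where $C_+$ is the component of the Clifford algebra containing $e_\Phi$. Every cubic extension arises in this way.
\end{prop}

\begin{proof}
The projections of $V$ on the $V_i$ span a $\Gamma$-stable algebra, which descends to a copy of $E$ in $A$. Let $A'$ be its centralizer, so that $A'\ot\Fs=\prod\End(V_i)$. The similitudes of \ref{galois} permute the $V_i$. Hence the quadratic pairs adjoint to the forms $q|_{V_i}$ descend to a quadratic pair $(\s',f')$ on the $E$-algebra $A'$. The involution $\s$ restricts to $\s'$ and $f$ restricts to $\Tr_{E/F}\circ f'$, because this is so over $\Fs$. The Clifford algebra of $(A',\s',f')$ becomes $\prod C_0(V_i)$ over $\Fs$, and the idempotent $(e_1,e_2,e_3)$ is fixed by $\Gamma$. It therefore splits that Clifford algebra as $Q_+\times Q_-$, with $Q_+\ot\Fs=\prod e_iC_0(V_i)$. By \ref{def}, $\Asf$ is a cubic extension of $(Q_+,Q_-)$.

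The idempotent $e_\Phi$ is fixed by $\Gamma$ and lies in one simple factor of $C_0(V)$. So $\Gamma$ preserves both factors, and the discriminant is trivial. Multiplication gives a $\Gamma$-equivariant map $\bigotimes_i e_iC_0(V_i)\to e_\Phi C_0(V)e_\Phi$. It is an isomorphism, as both sides are $\End(X_1\ot X_2\ot X_3)$ by \eqref{corners}. Taking invariants, we find $N_{E/F}(Q_+)\cong e_\Phi C_+e_\Phi$, which is Brauer-equivalent to $C_+$. The same argument with the idempotents $1-e_i$ applies to $Q_-$ and $C_-$.

Conversely, let $\Asf$ be a cubic extension of $(Q_+,Q_-)$. The primitive idempotents of $E\ot\Fs$ are symmetric, so they give a decomposition $V=V_1\perp V_2\perp V_3$. Each $V_i$ is a nonzero module over a matrix algebra of degree 4, hence has dimension exactly 4. Over $\Fs$, the pair $(\binv\ot\binv,f_\ot)$ is then adjoint to the forms $q|_{V_i}$, and the identity of the factor $Q_+$ of its Clifford algebra provides the $e_i$.
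\end{proof}

\begin{eg}\label{transfer}
Let $\phi$ be a quadratic form on a 12-dimensional $F$-vector space $V_0$, and take $\Asf=\Ad_\phi$ and $V=V_0\ot\Fs$. A $\Gamma$-stable frame makes $V_0$ a free $E$-module of rank 4. The forms $q|_{V_i}$ descend to a quadratic form $\phi'\colon V_0\to E$ with $\phi=\Tr_{E/F}\circ\phi'$. As $\phi'$ has trivial discriminant, it is similar to the norm form of $Q=Q_+\cong Q_-$. So
\[
\phi\cong\Tr_{E/F}(\qform{\la}n_Q)\quad\text{for some $\la\in E^\times$.}
\]
Conversely, every such transfer has a $\Gamma$-stable frame. It therefore has trivial discriminant and Clifford invariant $[N_{E/F}(Q)]$.
\end{eg}

\section{Pencils of half-spinors}

In this section, $(V,q)$ is a 12-dimensional quadratic space over $\Fs$, and $S_+$ is either half of $S$. Points of varieties, subspaces and frames are taken over an algebraic closure, and we call them \emph{rational} if they are defined over $\Fs$.

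\begin{para}\label{pure}
We recall some facts from \cite[Ch.~III]{Ch}, valid in every characteristic. The elements of $S$ killed by a Lagrangian $U$ form a line, which is the image of the product $u_1\cdots u_6\in C_0(V)$ of a basis of $U$. Its nonzero elements are the \emph{pure spinors} belonging to $U$, and $U$ is the annihilator in $V$ of any one of them. The pure spinors in $S_+$ form a smooth variety $\mathcal P$ of dimension 16.

Say that $p,p'\in\mathcal P$ are \emph{opposite} if their Lagrangians $U,U'$ are complementary. We can then identify $S$ with the exterior algebra $\Lambda U'$, in such a way that $p=1$, that $p'$ spans $\Lambda^6U'$, and that $S_+$ is the even part. The tangent spaces to $\mathcal P$ at $p$ and $p'$ are $\Lambda^0U'\oplus\Lambda^2U'$ and $\Lambda^4U'\oplus\Lambda^6U'$.
\end{para}

The next lemma is known. See \cite[Prop.~2]{Hi} over $\mathbb C$, and \cite{Ce} for an arbitrary base and further references. We include the short proof.

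\begin{lem}\label{secant}
The sums of two opposite pure spinors form a dense open subset $\cO$ of $S_+$. The two summands of $v\in\cO$ are unique up to order, and they are rational if $v$ is.
\end{lem}

\begin{proof}
The opposite pairs form an open subset of $\mathcal P\times\mathcal P$. On it, the map $(p,p')\mapsto p+p'$ is \'etale, because the two tangent spaces in \ref{pure} are complementary in $S_+$. So its image is open, its fibers are finite, and the points above a rational point are rational. The connected group $\SL(U')$ acts compatibly on $V$ and on $S=\Lambda U'$, and it fixes $p+p'$. It therefore fixes every point of the fiber above $p+p'$. But $U$ and $U'$ are non-isomorphic simple $\SL(U')$-modules, so they are the only Lagrangians that this group preserves. As $p$ and $p'$ are linearly independent, the fiber is $\{(p,p'),(p',p)\}$.
\end{proof}

Thus $v\in\cO$ determines a decomposition $V=U\oplus U'$, up to order. We write $K_v\subset\End(V)$ for the algebra spanned by the two projections.

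We now pass from one spinor to two. Over $\mathbb C$, the space $S_+\times S_+$ is the isotropy representation of the symmetric pair $(E_7,D_6+A_1)$, whose generic stabilizer is classically known to have type $3A_1$. This suggests the following statement, which we prove directly.

\begin{prop}\label{pencil}
There is a dense open subset $\cU$ of $S_+\times S_+$ such that, for each $(v,w)\in\cU$, exactly one frame $\Phi$ satisfies $v,w\in S_\Phi$. If $v$ and $w$ are rational, so is $\Phi$.
\end{prop}

\begin{proof}
To a frame $\Phi$, with coordinates as in \ref{frames}, we attach the 12-dimensional algebra
\[
R_\Phi=\prod_i\End(X_i)\ot1\ \subset\ \End(V).
\]
It depends only on $\Phi$, since its $i$-th factor consists of the endomorphisms of $V_i$ that preserve every plane $X_i\ot y$. Conversely, it determines $\Phi$. Indeed, the $V_i$ are the images of its primitive central idempotents, and the planes $x\ot Y_i$ are the images of its elements of rank 2. We claim that
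\begin{equation}\label{inside}
K_v\subset R_\Phi\quad\text{for every $v\in S_\Phi\cap\cO$.}
\end{equation}
The connected group $\prod\SL(Y_i)$ acts compatibly on $V$ and $S$, and it fixes $v$ by \eqref{corners}. By Lemma \ref{secant}, it preserves both Lagrangians attached to $v$, so it commutes with $K_v$. Its commutant in $\End(V)$ is $R_\Phi$, and this proves the claim.

Suppose that $S_\Phi\subset S_+$. Call a pair $(v,w)$ of elements of $S_\Phi\cap\cO$ \emph{good for $\Phi$} if $K_v$ and $K_w$ generate $R_\Phi$. Such a pair has the two properties in the statement. First, if $v,w\in S_{\Psi}$ for a frame $\Psi$, then $R_\Phi\subset R_\Psi$ by \eqref{inside}; so these algebras are equal and $\Psi=\Phi$. Second, if $v$ and $w$ are rational, then so are $K_v$, $K_w$ and $R_\Phi$. The center of $R_\Phi$ is then an \'etale $\Fs$-algebra, hence is split, and the $V_i$ are rational. The $e_i$ are rational for the same reason. It remains to see that a general pair in $S_+\times S_+$ is good for some frame.

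\smallskip
Fix $\Phi$ with $S_\Phi\subset S_+$. If $a_i,b_i$ is a basis of $X_i$ for each $i$, then
\[
v=a_1\ot a_2\ot a_3+b_1\ot b_2\ot b_3
\]
belongs to $\cO$. The algebra $K_v$ contains $\eps=(\eps_1,\eps_2,\eps_3)\in R_\Phi$, where $\eps_i$ is the projection of $X_i$ that fixes $a_i$ and kills $b_i$. The map sending the three bases to $v\in S_\Phi$ has surjective differential, so it is dominant. Define $w$ and $\eta=(\eta_1,\eta_2,\eta_3)\in K_w$ in the same way from three further bases. The endomorphism $\eps_i-\eta_i$ of $X_i$ has trace 0, and its square is the scalar $1-\Tr(\eps_i\eta_i)$. For a general choice of bases, these three scalars are distinct, so $(\eps-\eta)^2$ generates the center of $R_\Phi$. Also for a general choice, $\eps_i$ and $\eta_i$ have no common eigenvector, so they generate $\End(X_i)$. Hence the pairs that are good for $\Phi$ contain a dense open subset $\cU_\Phi$ of $S_\Phi\times S_\Phi$.

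Finally, consider the map
\[
\Spin(V)\times\cU_\Phi\to S_+\times S_+,\qquad(g,v,w)\mapsto(gv,gw).
\]
Its source is irreducible of dimension $66+16=82$, and $(gv,gw)$ is good for $g\Phi$. By the uniqueness proved above, the fiber over a point of $\cU_\Phi$ embeds in the stabilizer of $\Phi$ in $\Spin(V)$. This stabilizer has the dimension of $\prod\SO(V_i)$, which is 18. So the image has dimension at least $82-18=64$, and it contains a dense open subset $\cU$ of $S_+\times S_+$.
\end{proof}

\section{Pfister's theorem in index at most 2}

\begin{thm}\label{main}
Let $\Asf$ be a central simple algebra of degree $12$ with quadratic pair over an arbitrary field $F$. Suppose that it has trivial discriminant, and write $C_+\times C_-$ for its Clifford algebra.
\begin{enumerate}
\item If $C_+$ has index at most $2$, then $\Asf$ is a cubic extension of a pair $(Q_+,Q_-)$ of quaternion algebras over a cubic \'etale $F$-algebra $E$, and $[N_{E/F}(Q_\pm)]=[C_\pm]$.
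\item If $C_+$ is split, one can take $E=F\times F\times F$. Moreover,
\[
\Asf\cong(A_0,\s_0)\ot(H,\rho,f_H),
\]
where $A_0$ has degree $6$, $\s_0$ is orthogonal, and $(H,\rho,f_H)$ is a quaternion algebra with quadratic pair. There is a quadratic \'etale algebra $K\subset H$ such that $\s$ induces a unitary involution on the centralizer $A_0\ot K$ of $K$, with discriminant algebra Brauer-equivalent to $A$.
\end{enumerate}
\end{thm}

We keep the notation of \ref{galois}, with $C_+\ot\Fs=\End(S_+)$. Subspaces of $S_+$ correspond to right ideals of this algebra. So $\Gamma$ acts on them, preserving inclusions and dimensions, by the rule $\gamma(cS_+)=\gamma(c)S_+$. In particular $\gamma(S_\Phi)=S_{\gamma\Phi}$, and by \ref{pure}, $\gamma$ sends the line of pure spinors belonging to $U$ to the line belonging to $\gamma U$.

\begin{proof}[Proof of Th.~\ref{main}(1)]
By Proposition \ref{descent}, we need a $\Gamma$-stable frame $\Phi$ with $S_\Phi\subset S_+$. If $F$ is finite, then $\Asf$ is adjoint to a hyperbolic form. We write that form as a sum of three hyperbolic forms of dimension 4, choose any $e_i$, and replace $e_3$ with $1-e_3$ if necessary.

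Let $F$ be infinite. The hypothesis on the index means that $C_+$ has a left ideal $I$ of dimension $2\cdot32$. Then $I\ot\Fs$ consists of the endomorphisms of $S_+$ that vanish on some subspace of codimension 2. Choose a basis $s,s'$ of a complement to that subspace. The map $c\mapsto(cs,cs')$ is a linear isomorphism $I\ot\Fs\to S_+\times S_+$. As $I$ is Zariski-dense in $I\ot\Fs$, some $c\in I$ is sent into the open set $\cU$ of Proposition \ref{pencil}. The plane $cS_+$, spanned by $cs$ and $cs'$, is then contained in $S_\Phi$ for a unique frame $\Phi$, and $\Phi$ is defined over $\Fs$. Since $\Gamma$ fixes $c$, this plane is also contained in $S_{\gamma\Phi}$ for every $\gamma\in\Gamma$. Hence $\gamma\Phi=\Phi$.
\end{proof}

For the second part, we need to descend a unitary involution. In characteristic $\ne2$, this descent is due to Qu\'eguiner-Mathieu and Tignol \cite[Th.~1.3]{QT2}.

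\begin{lem}\label{unitary}
Let $K$ be a quadratic \'etale $F$-algebra with nontrivial automorphism $\iota$, let $B_0$ be a quaternion $K$-algebra, and let $\tau$ be a unitary $K/F$-involution on $B=M_3(B_0)$. Then $\Bt\cong(M_3(Q),\s_0)\ot(K,\iota)$ for a quaternion $F$-algebra $Q$ and an orthogonal involution $\s_0$ that fixes the three diagonal matrix units.
\end{lem}

\begin{proof}
If $K=F\times F$, then $B=M_3(Q)\times M_3(Q)^{\mathrm{op}}$ with the exchange involution, and every involution of the first kind on $M_3(Q)$ is a descent of $\tau$. We take the tensor product of the transpose with an orthogonal involution on $Q$. If $K$ is a field and $B$ is split, then $\tau$ is adjoint to a diagonal hermitian form, whose entries lie in $F$. We take $\s_0$ adjoint to the bilinear form with the same entries.

Suppose that $B_0$ is a division algebra. Then $\tau(b)=h^{-1}\theta(b)^th$, where $\theta$ is a unitary involution on $B_0$ and $h$ is diagonal with $\theta$-symmetric entries $h_1,h_2,h_3$. For any nonzero $\theta$-symmetric $u\in B_0$, we may replace $(\theta,h)$ with $(\Int(u)\circ\theta,uh)$. The symmetric elements form an $F$-vector space of dimension 4, and the three linear forms $u\mapsto\Trd(uh_i)$ on it take values in $F$. So we can choose $u\neq0$ with $\Trd(uh_i)=0$ for all $i$. We can also arrange that the $uh_i$ are not all in $F$: this is automatic unless the $h_i$ are proportional over $F$, and then $u$ ranges over a space of dimension 3. Thus we may assume that the $h_i$ have trace 0 and are not all in $F$.

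By Albert's theorem \cite[2.22]{KMRT}, $(B_0,\theta)=(Q,\binv)\ot(K,\iota)$ for some $Q$. Pick $\delta\in K^\times$ with $\iota(\delta)=-\delta$, taking $\delta=1$ in characteristic 2. As $\bar h_i=-h_i$ and $\theta(h_i)=h_i$, the element $\delta h_i$ is fixed by $1\ot\iota$, so it lies in $Q$. Hence $\tau$ restricts to the involution $\s_0(b)=(\delta h)^{-1}\bar b^t(\delta h)$ of $M_3(Q)$. This is orthogonal by \cite[2.7]{KMRT}, because $\delta h$ is skew-symmetric and, in characteristic 2, is not alternating.
\end{proof}

\begin{proof}[Proof of Th.~\ref{main}(2)]
We first find a $\Gamma$-stable pair $\{U,U'\}$ of complementary Lagrangians whose pure spinors are in $S_+$. This is clear if $F$ is finite. Otherwise we use the open set $\cO$, following the idea of \cite{GQ}. The argument in part (1), applied to a left ideal of dimension 32, gives a $\Gamma$-stable line $\Fs v$ with $v\in\cO$. Let $U,U'$ be the Lagrangians attached to $v$. For $\gamma\in\Gamma$, the line $\Fs v$ lies in the sum of the lines of pure spinors belonging to $\gamma U$ and $\gamma U'$, and differs from both. So $\{\gamma U,\gamma U'\}=\{U,U'\}$ by Lemma \ref{secant}.

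Let $\eps$ be the projection on $U$ along $U'$. The span of $\eps$ and $\s(\eps)=1-\eps$ descends to a quadratic \'etale algebra $K\subset A$ on which $\s$ acts as $\iota$. Pick $\ell\in K$ with $\ell+\iota(\ell)=1$, so that $\ell=\alpha\eps+(1-\alpha)(1-\eps)$ for some $\alpha\in\Fs$. If $b_q$ is the polar form of $q$, then $q(u)=b_q(u,\eps u)=b_q(u,(1-\eps)u)$ for all $u\in V$. Hence $q(u)=b_q(u,\ell u)$, which means that
\begin{equation}\label{semitrace}
f(a)=\Trd_A(\ell a)\quad\text{for all symmetric $a\in A$.}
\end{equation}

The centralizer $B$ of $K$ has degree 6 and is Brauer-equivalent to $A\ot K$. Its exponent divides 2, hence so does its index. Lemma \ref{unitary}, applied to $\tau=\s|_B$, gives a $\s$-stable subalgebra $A_0=M_3(Q)$ with $B=A_0\ot K$, on which $\s$ induces an orthogonal involution $\s_0$. The centralizer $H$ of $A_0$ in $A$ is a $\s$-stable quaternion algebra containing $K$. Put $\rho=\s|_H$. This involution is orthogonal in characteristic $\ne2$, because $\s$ and $\s_0$ are. It is symplectic in characteristic 2, because $1=\ell+\rho(\ell)$. In both cases, $f_H(a)=\Trd_H(\ell a)$ defines a quadratic pair $(\rho,f_H)$ on $H$, and \eqref{semitrace} says that $\Asf=(A_0,\s_0)\ot(H,\rho,f_H)$ in the sense of \cite[5.18]{KMRT}.

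The diagonal matrix units of $A_0$ are symmetric and commute with $K$. They give a decomposition $V=V_1\perp V_2\perp V_3$ into $\Gamma$-stable subspaces of dimension 4, with $V_i=(V_i\cap U)\oplus(V_i\cap U')$. These two summands are complementary Lagrangians of $V_i$, so they belong to the same ruling, which is therefore $\Gamma$-stable. We obtain a frame $\Phi$ whose three members are fixed by $\Gamma$. By \ref{frames}, $S_\Phi$ contains the pure spinors belonging to $U$, so $S_\Phi\subset S_+$. Proposition \ref{descent} now gives (1) with $E=F\times F\times F$.

It remains to compute the discriminant algebra. The group $\SU\Bt$ is simply connected, so its inclusion in the orthogonal group lifts to $\Spin\Asf$. This gives a homomorphism $\SU\Bt\to\GL_1(C_-)$. Over $\Fs$, it is the action of $\SL(U')$ on $S_-=\Lambda^1U'\oplus\Lambda^3U'\oplus\Lambda^5U'$. The summands are simple and only the middle one has dimension 20, so the projection $\pi$ on it is fixed by $\Gamma$. Thus $\pi C_-\pi$ is the Tits algebra of $\SU\Bt$ for the third exterior power, which is the discriminant algebra of $\Bt$ \cite[\S27.B]{KMRT}. Its Brauer class is $[C_-]=[A]$.
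\end{proof}

Combining Theorem \ref{main}(1) with Example \ref{transfer}, we obtain:

\begin{cor}\label{forms}
A $12$-dimensional quadratic form has trivial discriminant and Clifford invariant of index $\le2$ if and only if it is isomorphic to $\Tr_{E/F}(\qform{\la}n_Q)$, where $E$ is a cubic \'etale $F$-algebra, $\la\in E^\times$, and $Q$ is a quaternion $E$-algebra whose corestriction has index $\le2$. \qed
\end{cor}

The next two examples show that Theorem \ref{main}(1) does not extend to index 4, and that in index 2 one cannot require $E$ to be split.

\begin{eg}\label{index4.eg}
Let $F$ be the field of iterated Laurent series over $\mathbb C$ in seven variables $a,b,c,d,x,y,z$, and let
\[
\phi=\qform{a}\qform{x,y,z,xy,xz,yz,xyz}\perp\qform{b,ab,c,d,cd}.
\]
This form is Witt-equivalent to $\qform{a}\pform{x,y,z}\perp\pform{a,b}\perp\pform{c,d}$. So it has trivial discriminant, and its Clifford invariant $(a,b)+(c,d)$ has index 4. We claim that \emph{$\Ad_\phi$ is not a cubic extension}.

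Suppose that $\phi\cong\Tr_{E/F}(\qform{\la}n_Q)$. Over an extension $L/F$ of degree 1 or 3, we have $E\ot L=L\times E'$ and $Q\ot L=Q_1\times Q'$, so $\phi_L$ has a subform similar to $n_{Q_1}$. The field $L$ is Henselian with residue field $\mathbb C$, and the seven variables still form a basis of $L^\times/L^{\times2}$. By Springer's theorem on valued fields, $\phi_L$ is anisotropic and each of its subforms is given by a subset of the twelve diagonal entries. By inspection, four entries whose product is a square are all among the first seven. Hence $Q_1=(u,v)$ for independent square classes $u,v$ in the group generated by $x,y,z$. By Example \ref{transfer},
\[
[N_{E'/L}(Q')]=(a,b)+(c,d)+(u,v).
\]
The algebra on the left has degree 4. The class on the right has index 8, because the six slots are independent in the value group modulo 2. This is a contradiction.
\end{eg}

\begin{eg}\label{nonsplit.eg}
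By \cite{HT} or \cite[\S16]{IK}, there is an 8-dimensional form $\psi$ over a field $k$ of characteristic $\ne2$, with trivial discriminant and Clifford invariant of index 4, that is not a sum of two 4-dimensional forms with trivial discriminant. Write its Clifford invariant as $[H]+[H']$ for quaternion division algebras $H,H'$. The form $\psi$ is anisotropic, as otherwise it would be similar to $n_H\perp-n_{H'}$. So $\phi=\psi\perp\qform{t}n_H$ is anisotropic over $k\ls{t}$. It has trivial discriminant and Clifford invariant $[H']$, of index 2.

Suppose that $\phi$ is a sum of three 4-dimensional forms with trivial discriminant. Write them as $\psi_i\perp\qform{t}\psi_i'$, with $\psi_i$ and $\psi'_i$ defined over $k$. By Springer's theorem, the $\psi_i$ add up to $\psi$ and the $\psi_i'$ add up to $n_H$. Each $\psi_i'$ has even dimension, so one of them is zero. The corresponding $\psi_i$ is a 4-dimensional subform of $\psi$ with trivial discriminant, which is impossible.
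\end{eg}

\begin{rmk}
We do not know whether the algebra $E$ in Theorem \ref{main}(1) can always be chosen not to be a field.
\end{rmk}

\section{Groups of type $E_7$ and the Kneser--Tits problem}

Let $G$ be an isotropic, simply connected, absolutely almost simple group over $F$. Write $G(F)^+$ for the subgroup generated by the $F$-points of the unipotent radicals of parabolic $F$-subgroups. The Kneser--Tits problem asks whether $G(F)^+=G(F)$; see \cite{Gi} for a survey. For $G=\SL_2(D)$ with $D$ a division algebra, the quotient is $\SK_1(D)$, which Platonov \cite{Pl} showed can be nontrivial. We transport this obstruction to groups of Tits index $E_{7,1}^{66}$, that is, of type $E_7$ with semisimple anisotropic kernel of type $D_6$. These kernels come from the algebras of Theorem \ref{main}(2), cf.\ \cite[Rem.~3.3]{GQ}.

\begin{thm}\label{KT}
Let $D$ be a central division algebra of degree $4$ over a field $k$, and let $F=k\ls{t}$. There is a simply connected $F$-group $G$ of Tits index $E_{7,1}^{66}$ such that $G(F)/G(F)^+$ maps onto $\SK_1(D)$.
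\end{thm}

Forms of $E_7$ were built from an algebra of degree 4 and a scalar by Allison and Faulkner \cite{AF} and by Tits \cite{Ti90}, and our group is of this kind. We study it through its building; for earlier uses of buildings in this problem, see \cite{CGP}.

\begin{para}\label{BT}
Let $F'$ be the maximal unramified extension of $F=k\ls{t}$, with Galois group $\Delta=\mathrm{Gal}(\ks/k)$. Let $G$ be a simply connected, absolutely almost simple $F$-group that splits over $F'$, and let $\mathcal B$ be its building over $F'$. For a $\Delta$-stable facet $\xi$, write $P_\xi$ for its stabilizer in $G(F)$, and $M_\xi$ for the reductive quotient of the special fiber of the parahoric group scheme. This is a connected reductive $k$-group, and there is a reduction map $r_\xi\colon P_\xi\to M_\xi(k)$. We use the following facts, which hold for every $k$; see \cite[4.6, 5.1, 5.2]{BT} or \cite{Pr}.
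\begin{enumerate}
\item[(a)] If $\xi$ is in the closure of a $\Delta$-stable facet $\omega$, then $r_\xi$ maps $P_\omega$ into a parabolic $k$-subgroup of $M_\xi$ whose reductive quotient is $M_\omega$, and the induced map $P_\omega\to M_\omega(k)$ is $r_\omega$.
\item[(b)] The fixed set $\mathcal B^\Delta$ is a Euclidean building whose dimension is the $F$-rank of $G$. Its chambers are the sets $\omega^\Delta$ for which $M_\omega$ has no proper parabolic $k$-subgroup. The closure of a chamber is a fundamental domain for $G(F)$.
\end{enumerate}
\end{para}

\begin{para}\label{group}
We now construct $G$. Let $G_0$ be the split simply connected group of type $E_7$. In Bourbaki's numbering, its simple affine roots consist of a chain
\[
\alpha_0,\ \alpha_1,\ \alpha_3,\ \alpha_4,\ \alpha_5,\ \alpha_6,\ \alpha_7
\]
of type $A_7$, and a root $\alpha_2$ joined only to $\alpha_4$. The coroots satisfy
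\begin{equation}\label{coroots}
-2\alpha_2^\vee=\alpha_0^\vee+2\alpha_1^\vee+3\alpha_3^\vee+4\alpha_4^\vee+3\alpha_5^\vee+2\alpha_6^\vee+\alpha_7^\vee.
\end{equation}
Let $x$ (resp.\ $y$) be the vertex of the standard alcove where all simple affine roots other than $\alpha_2$ (resp.\ $\alpha_4$) vanish, and let $\omega$ be the edge joining them.

The chain defines an $F$-homomorphism $j\colon\SL_8\to G_0$, whose kernel is $\mu_2$ by \eqref{coroots}. We normalize $j$ so that the simple root subgroups of $\SL_8(\ks)$ go to the affine root subgroups of the chain; thus the parameter of the first one is multiplied by $t$. Then $j(\SL_8(\ks))$ fixes $x$, and $j$ identifies the reductive quotient at $x$ with $\SL_8/\mu_2$. The reductive quotient at $\omega$ is the Levi subgroup with two diagonal blocks of size 4. The one at $y$ has type $A_3+A_3+A_1$. It is generated by this Levi subgroup and a normal subgroup $\SL_2$ with roots $\pm\alpha_2$.

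The root $\alpha_2$ restricts to minus the fourth fundamental weight of $\SL_8$, so $j(\mu_4)$ is central in $G_0$. Hence $g\mapsto j(\mathrm{diag}(g,g))$ induces a homomorphism from $\PGL_4$ to the adjoint group of $G_0$. We define $G$ to be the twist of $G_0$ by a cocycle $\Delta\to\PGL_4(\ks)$ that defines $D$.

The group $\PGL_4(\ks)$ is generated by elementary and diagonal matrices, and these fix $x$ and $y$. So the twisted action of $\Delta$ on $\mathcal B$ fixes the closure of $\omega$ pointwise. Moreover, $\PGL_4$ centralizes the subgroup $\SL_2$ with roots $\pm\alpha_2$, because $\alpha_2$ is orthogonal to both blocks. So this $\SL_2$ and its torus $T=\alpha_2^\vee(\Gm)$ are unaffected by the twist. We conclude that
\[
M_x=\SL_2(D)/\mu_2,\qquad M_\omega=\text{the diagonal subgroup of $M_x$},\qquad M_y=M_\omega\cdot\SL_2,
\]
where $M_\omega$ is the centralizer of $T$ both in $M_x$ and in $M_y$.

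As $D$ is a division algebra, $M_\omega$ has no proper parabolic $k$-subgroup. By \ref{BT}(b), $\omega$ is a chamber of $\mathcal B^\Delta$. So $\mathcal B^\Delta$ is a tree and $G$ has $F$-rank 1. Thus $\alpha_2^\vee(\Gm)$ is a maximal split torus of $G$. The roots orthogonal to $\alpha_2$ form a system of type $D_6$, so $G$ has Tits index $E_{7,1}^{66}$.
\end{para}

\begin{proof}[Proof of Th.~\ref{KT}]
The group $G(F)$ acts on a tree with the segment from $x$ to $y$ as a fundamental domain. By \cite[I.4.1, Th.~6]{Se},
\begin{equation}\label{amalgam}
G(F)=P_x*_{P_\omega}P_y.
\end{equation}
We define a homomorphism to $\SK_1(D)$ on each factor.

The map $g\mapsto(g,1)$ identifies $M_x$ with the quotient of
\[
\{(g,\la)\in\GL_2(D)\times\Gm\mid\Nrd(g)=\la^4\}
\]
by the subgroup $\{(c,c^2)\}\cong\Gm$. By Hilbert's Theorem 90, every element of $M_x(k)$ is the class $[g,\la]$ of a pair defined over $k$. Let $\det\colon\GL_2(D)\to D^\times/[D^\times,D^\times]$ be the Dieudonn\'e determinant, and put
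\[
\chi_x[g,\la]=\la^{-1}\det g.
\]
This is well defined, because the scalar matrix $c$ has determinant $c^2$. Its value has reduced norm $\la^{-4}\Nrd(g)=1$. So $\chi_x$ is a homomorphism $M_x(k)\to\SK_1(D)$, and it is trivial on unipotent triangular matrices. By \eqref{coroots},
\[
\alpha_2^\vee(c^2)=[\mathrm{diag}(c^{-1},c),1]=[\mathrm{diag}(1,c^2),c^2].
\]
A cocharacter is determined by its square, so $\alpha_2^\vee(c)=[\mathrm{diag}(1,c),c]$. Therefore \emph{$\chi_x$ is trivial on $T(k)$}.

In $M_y$, the intersection of $M_\omega$ with the normal subgroup $\SL_2$ is the centralizer of $T$ in $\SL_2$, which is $T$. Hence $M_y/\SL_2\cong M_\omega/T$. Since $T$ is split, the group of $k$-points of this quotient is $M_\omega(k)/T(k)$. We may thus define $\chi_y$ as the composition
\[
M_y(k)\longrightarrow M_\omega(k)/T(k)\xrightarrow{\ \chi_x\ }\SK_1(D).
\]
It agrees with $\chi_x$ on $M_\omega(k)$ and is trivial on $\SL_2(k)$.

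Consider the parabolic subgroups of $M_x$ and $M_y$ attached to $\omega$ by \ref{BT}(a). The unipotent radical of the first consists of unipotent triangular matrices, and that of the second lies in $\SL_2$. So $\chi_x\circ r_x$ and $\chi_y\circ r_y$ have the same restriction to $P_\omega$, namely $\chi_x\circ r_\omega$. By \eqref{amalgam}, they extend to a homomorphism $\chi\colon G(F)\to\SK_1(D)$.

Twisting $j$ gives a homomorphism $\SL_2(D)\to P_x$. For $d\in D$ of reduced norm 1, $\chi$ sends the image of $\mathrm{diag}(1,d)$ to the class of $d$. Hence $\chi$ is surjective. Finally, $G(F)^+$ is perfect \cite{Ti64} and $\SK_1(D)$ is abelian, so $\chi$ is trivial on $G(F)^+$.
\end{proof}

\begin{cor}\label{KT.cor}
Over $F=\mathbb C\ls{a}\ls{b}\ls{c}\ls{d}\ls{t}$, there is a simply connected group $G$ of Tits index $E_{7,1}^{66}$ with $G(F)\ne G(F)^+$. The variety of $G$ is not stably rational.
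\end{cor}

\begin{proof}
Take $D=(a,b)\ot(c,d)$ over $k=\mathbb C\ls{a}\ls{b}\ls{c}\ls{d}$. It is well known that $\SK_1(D)\ne1$, and we recall why. The algebra $D$ is a division ring of iterated twisted Laurent series over $\mathbb C$, in four variables that commute up to sign. Taking leading terms is a homomorphism from $D^\times$ to the group of nonzero monomials, whose commutator subgroup is $\{\pm1\}$. So $\sqrt{-1}$ is not in $[D^\times,D^\times]$, although its reduced norm is 1. Theorem \ref{KT} now gives the first assertion.

The quotient $G(F)/G(F)^+$ is the group of $R$-equivalence classes of $G(F)$ \cite[Th.~7.2]{Gi}. That group is trivial when $G$ is stably rational, and the second assertion follows.
\end{proof}

\end{document}
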